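\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\T}{\mathcal T}
\newcommand{\Sy}{\mathcal S}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\vv}{\langle v\rangle}

\begin{document}

\title{Optimal Regularity of the Boltzmann Equation\\ with Specular Reflection in Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known derivative estimates for the cutoff Boltzmann equation with specular reflection in a strictly convex domain blow up at the grazing set. We determine the actual first-order regularity there. For smooth compatible data of any size, the solution is Lipschitz on the closed phase space, with no kinetic weight, for as long as it keeps a Gaussian bound. It is $C^1$ across the grazing set except at zero velocity, and in every such domain it can fail to be $C^1$ at zero velocity. For Lipschitz data we prove the weighted estimate of Guo, Kim, Tonon and Trescases with the endpoint powers of the kinetic distance, and we show that these powers are optimal.
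\end{abstract}

\tableofcontents

\section*{Introduction}

A dilute gas in a container $\Omega\subset\R^3$ is described by a density $F(t,x,v)$ solving
\begin{equation}\label{BE}
\p_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0,
\end{equation}
where
\[
Q(F_1,F_2)=Q^+(F_1,F_2)-\nu(F_1)F_2=\int_{\R^3}\!\int_{\mathbb S^2}|v-u|^\kappa q_0(\vartheta)\big[F_1(u')F_2(v')-F_1(u)F_2(v)\big]\dd\omega\dd u .
\]
Here $v'=v-[(v-u)\cdot\omega]\omega$, $u'=u+v-v'$, and $\vartheta$ is the angle between $v-u$ and $\omega$. We assume $0\le\kappa\le1$ and $0\le q_0(\vartheta)\le C|\cos\vartheta|$. No smoothness of $q_0$ is required.

The domain $\Omega=\{\xi<0\}$ is bounded, with $\xi\in C^\infty$ and $\nabla^2\xi\ge C_\xi I>0$ on $\bar\Omega$. Its outward normal is $n$. The grazing set and its zero-velocity part are
\[
\gamma_0=\{(x,v)\in\p\Omega\times\R^3:\ n(x)\cdot v=0\},\qquad\gamma_*=\p\Omega\times\{0\}.
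\]
A function $\phi$ is \emph{specular} if $\phi(x,v)=\phi(x,v-2(n(x)\cdot v)n(x))$ for $x\in\p\Omega$. By a \emph{solution on $[0,T]$} we mean a function which satisfies the Duhamel form of \eqref{BE} along almost every specular trajectory and obeys
\begin{equation}\label{gauss}
|F(t,x,v)|\le Ce^{-\theta|v|^2},\qquad0\le t\le T,
\end{equation}
for some $\theta>0$. Data with a Gaussian bound give such a solution for a short time. Global ones near a Maxwellian are constructed in \cite{Guo10,KL18}.

Guo \cite{Guo10} proved continuity away from $\gamma_0$. The first derivative estimates are due to Guo, Kim, Tonon and Trescases \cite{GKTT}, and are expressed through their kinetic distance
\[
\alpha(x,v)=|v\cdot\nabla\xi(x)|^2-2\xi(x)\,v\cdot\nabla^2\xi(x)v ,
\]
which vanishes on $\gamma_0$. For $0<\kappa\le1$, their specular theorem (Theorem 3 of the arXiv version) bounds $\alpha^\beta\nabla_xF$ and $\alpha^{\beta-1/2}\nabla_vF$ for $1<\beta<\frac32$, up to velocity weights, and gives $C^1$ regularity away from $\gamma_0$. They reach $\beta=1$ only in two-dimensional domains and for more regular kernels.

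Later work on specular reflection treats free transport in a disk \cite{KoL}, with bounds that again blow up at $\gamma_0$, and H\"older regularity in non-convex domains \cite{KL24,AL1,AL2}. For diffuse reflection, which we do not consider, Chen and Kim \cite{CK} reached $W^{1,p}_x$ with $p<3$. Vlasov equations have unweighted bounds when the data are flat near $\gamma_0$ \cite{HV}, but collisions destroy flatness. To our knowledge, no Lipschitz bound up to $\gamma_0$ was known for \eqref{BE} in a strictly convex domain.

\medskip
\noindent\textbf{1. Lipschitz data}

\begin{theorem}\label{T1}
Let $F$ be a solution on $[0,T]$. Assume that $F_0$ is Lipschitz and specular, with $|\nabla_{x,v}F_0|\lesssim e^{-\theta_1|v|^2}$ for some $0<\theta_1<\theta$. Then for some $\varpi>0$, almost everywhere,
\[
|\p_tF|+\frac{\alpha}{\vv^2}|\nabla_xF|+\sqrt\alpha\,|\nabla_vF|\lesssim\vv e^{\varpi t\vv-\theta_1|v|^2}.
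\]
\end{theorem}

This is the endpoint $\beta=1$ in three dimensions, and $\kappa=0$ is allowed. The proof does not differentiate the specular cycles. It uses vector fields tangent to the boundary and to $\gamma_0$, in the spirit of the conormal estimates for characteristic hyperbolic problems \cite{Rauch}. These fields have two generating families. One has good commutators with $v\cdot\nabla_x$, and the other obeys the Leibniz rule for $Q$.

\medskip
\noindent\textbf{2. Smooth data}

\smallskip
The formal time derivatives of $F$ at $t=0$ are
\[
F^{(0)}=F_0,\qquad F^{(j+1)}=-v\cdot\nabla_xF^{(j)}+\sum_{i=0}^j\binom jiQ(F^{(i)},F^{(j-i)}).
\]
We call $F_0$ \emph{compatible} if every $F^{(j)}$ is specular. This holds, for instance, if $F_0$ vanishes or equals $e^{-|v|^2/2}$ near $\p\Omega$. The following is the main result.

\begin{theorem}\label{T2}
Let $F$ be a solution on $[0,T]$. Assume that $F_0\in C^\infty(\bar\Omega\times\R^3)$ is compatible and that each of its derivatives is $O(e^{-\theta|v|^2})$. Then for every $\theta'<\theta$,
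\[
|\p_tF|+|\nabla_xF|+|\nabla_vF|\lesssim e^{-\theta'|v|^2}.
\]
Moreover $F\in C^1\big([0,T]\times((\bar\Omega\times\R^3)\setminus\gamma_*)\big)$.
\end{theorem}

There is no smallness assumption on $F_0$ or on $T$, although the constants grow with $T$. We have not determined how few derivatives and compatibility conditions suffice. The specular blow-up example in the appendix of \cite{GKTT} violates a compatibility condition, so it does not conflict with the theorem.

Near $\gamma_0$ a particle bounces rapidly while following a geodesic of $\p\Omega$, as in the gliding rays of \cite{Mel}. We first bound three conormal derivatives. We then subtract the solution of a transport equation posed on $\gamma_0$ and show that the difference vanishes to increasing order, each gain coming from the velocity integration in $Q$. Two further ingredients give the sharp order. One moves a velocity derivative of $Q^+$ onto the argument of our choice; it is related to the smoothing found by Lions \cite{Lions}, but uses no regularity of $q_0$. The other is a cancellation over a single bounce.

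\medskip
\noindent\textbf{3. Optimality}

\begin{theorem}\label{T3}
(i) Let $\xi=|x|^2-1$ and $F_0=\delta|x\cdot v|e^{-|v|^2}$ with $\delta>0$ small. At $t=1$, neither $\alpha|\nabla_xF|$ nor $\sqrt\alpha|\nabla_vF|$ tends to zero at $\gamma_0\setminus\gamma_*$.

(ii) Let $\Omega$ be any domain as above, $x_0\in\p\Omega$, and $q_0\not\equiv0$. There are $0\le F_0\in C_c^\infty(\Omega\times\R^3)$ and $t>0$ such that $\nabla_xF(t)$ has no limit at $(x_0,0)$.
\end{theorem}

Thus the powers of $\alpha$ in Theorem \ref{T1} cannot be lowered, and $\gamma_*$ cannot be removed from Theorem \ref{T2}.

\section{Preliminary}

Constants depend on $q_0$ only through the constant in the cutoff assumption. We write $A\preceq B$ if $|A|\lesssim e^{-\theta'|v|^2}B$ for every $\theta'<\theta$. This notation ignores factors $e^{C\vv}$. For $\nu$ and its derivatives, the Gaussian in it is replaced by a power of $\vv$. The symbol $\nabla$ means $\nabla_{x,v}$.

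In a collar $r=\operatorname{dist}(x,\p\Omega)<r_0$ write $x=y-rn(y)$, with local coordinates $y$ on $\p\Omega$, and put
\[
w=-n(y)\cdot v,\qquad\eta_i=v\cdot\p_{y_i}x,\qquad z=(y,\eta).
\]
Then $|v|^2=w^2+h^{ij}(r,y)\eta_i\eta_j$, and Hamilton's equations give
\begin{equation}\label{split}
\T:=v\cdot\nabla_x=\T_\perp+\T_\parallel,\qquad\T_\perp=w\p_r-g\p_w,\qquad\T_\parallel=B\cdot\p_z,
\end{equation}
where $g=\frac12\p_rh^{ij}\eta_i\eta_j$ and $B=(h^{ij}\eta_j,-\frac12\p_yh^{ij}\eta_i\eta_j)$. Neither $g$ nor $B$ depends on $w$, and convexity gives $g\asymp|\eta|^2$. Specular means even in $w$ at $r=0$.

We also use the components $\bar v$ of $v$ in an orthonormal tangent frame at $y$, so that $|\bar v|\asymp|\eta|$. Derivatives in the coordinates $(r,y,w,\bar v)$ are written $D_r,D_y$. Thus $D_r=-n(y)\cdot\nabla_x$, and $D_r-\p_r$, $D_y-\p_y$ are smooth combinations of the fields $\eta_i\p_{\eta_j}$.

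Define
\[
\sigma^4=g^2+w^4+w^2+r^2,\qquad\rho^2=w^2+2gr+r^2,\qquad d=\rho^2/\sigma^2 .
\]
These satisfy
\begin{equation}\label{rel}
\begin{gathered}
\sigma^2\asymp|v|^2+|w|+r,\qquad\rho\asymp|w|+\sigma\sqrt r,\qquad d\asymp r+w^2/\sigma^2,\\
r\lesssim d\lesssim\rho\lesssim\sigma^2,\qquad\sqrt\alpha\lesssim\rho\lesssim\sigma\lesssim\vv .
\end{gathered}
\end{equation}
Using a cutoff in $r$, we arrange that $\sigma=\rho=\vv$ and that $r$ is constant away from the collar.

For $m>0$ let $\Sy(m)$ be the class of functions which are smooth in $\{r>0\}$ and satisfy
\[
|\p_r^i\p_w^j\p_y^\mu\p_\eta^\beta a|\lesssim m\,r^{-i}\rho^{-j}\sigma^{-|\beta|}\quad\text{for all }i,j,\mu,\beta .
\]
Let $\V$ be the span of $r\p_r,\ \rho\p_w,\ \p_y,\ \sigma\p_\eta$ over $\Sy(1)$. Away from the boundary the corresponding fields are $\p_x$ and $\vv\p_v$. We have $r\in\Sy(r)$, $w\in\Sy(\rho)$, $\eta\in\Sy(\sigma)$ and $g\in\Sy(\sigma^2)$. Hence $\sigma^s\in\Sy(\sigma^s)$ and $\rho^s\in\Sy(\rho^s)$ for all real $s$, by \eqref{rel} and the chain rule. Also $\T_\parallel\in\vv\V$ and $\T g\in\Sy(\sigma^3)$, so
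\begin{equation}\label{slow}
\T\sigma^4=2g\T g-(4w^3+2w)g+2rw\in\Sy(\vv\sigma^4),\qquad\T\rho^2=2r(\T g+w)\in\Sy(\vv\rho^2).
\end{equation}

The next lemma contains versions of the Velocity lemma of \cite{Guo10} and of the time integration behind the non-local to local estimate of \cite{GKTT}.

\begin{lemma}\label{Lvel}
Along a trajectory of duration $\tau$, the functions $\sigma,\rho,d$ change by a factor of at most $e^{C\vv\tau}$. For $0\le\delta<1$ we have $\int(d/r)^\delta\dd s\lesssim\vv(1+\tau)$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{slow}, since $\sigma$ and $\rho$ are even in $w$. For the second, let $\chi(r)$ be a cutoff to the collar and $\psi=\chi\,w\sigma^{-2}(r/d)^{1-\delta}$. This function is bounded, vanishes at $r=0$, and satisfies
\[
\T\psi=(1-\delta)\chi\frac{w^2}{\sigma^2d}\Big(\frac dr\Big)^\delta+O(\vv).
\]
By \eqref{rel}, $(d/r)^\delta\le C\T\psi+C\vv$. Integrate along the trajectory.
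\end{proof}

Put $a=v'-v$ and $b=u'-v$. Carleman's representation reads
\begin{equation}\label{carl}
Q^+(G_1,G_2)(v)=\iint\mathbf k(a,b)\,G_1(v+b)\,G_2(v+a)\,\delta_0(a\cdot b)\dd a\dd b,\qquad0\le\mathbf k\lesssim|a+b|^{\kappa-1}.
\end{equation}
Indeed $\dd\omega\dd u=2|a|^{-1}\delta_0(a\cdot b)\dd a\dd b$ and $|\cos\vartheta|=|a|/|a+b|$. The kernel $\mathbf k$ depends only on $(|a|,|b|)$ and is homogeneous of degree $\kappa-1$. These properties are symmetric in $a$ and $b$. For fixed $x$ and a small $c>0$, set
\[
I_k(\varphi)=\int_{\R^3}|v-v'|^{-k}\varphi(x,v')e^{-c|v'|^2}\dd v',\qquad k=1,2.
\]

\begin{lemma}\label{Lint}
Let $p\ge0$ and $0\le s<\frac12$. Then
\[
I_k(\sigma^{-p}d^{-s})\lesssim\begin{cases}1,&p+2s<4-k,\\1+|\eta|^{-k},&p+2s<4,\end{cases}
\qquad
I_1(\sigma^{-p}d^{-1})\lesssim r^{-1/2}\begin{cases}1,&p<2,\\1+|\eta|^{-1},&p<3.\end{cases}
\]
\end{lemma}

\begin{proof}
Use $|v-v'|^{-k}\le|\bar v-\bar v'|^{\gamma-k}|w-w'|^{-\gamma}$, with $\gamma=0$ if $k=1$ and $\gamma>0$ small if $k=2$. On a dyadic shell $\sigma(v')\asymp\lambda\le1$ we have $|\bar v'|\lesssim\lambda$, $|w'|\lesssim\lambda^2$ and $d\asymp r+w'^2/\lambda^2$. The $\bar v'$ integral is
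\[
\lesssim\lambda^{2-k+\gamma}\min\{1,(\lambda/|\eta|)^{k-\gamma}\}.
\]
The $w'$ integral of $|w-w'|^{-\gamma}d^{-s}$ is $\lesssim\lambda^{2-2s-2\gamma}$, and that of $d^{-1}$ is $\lesssim\lambda r^{-1/2}$. Multiply by $\lambda^{-p}$ and sum over $\lambda$. The region $\sigma\ge1$ is treated like the shell $\lambda=1$, with the Gaussian absorbing powers of $\langle v'\rangle$.
\end{proof}

\begin{lemma}\label{LQ}
Fix $x\in\Omega$. The following bounds hold for either order of the arguments of $Q^+$.

(i) If $G_1\preceq\varphi$ and $G_2\preceq\sigma^{-q}$, with $q=0$ or $1\le q<2$, then
\[
Q^+(G_1,G_2)\preceq(1+|v|^{-q})I_1(\varphi).
\]
For $q=2$ the same holds with an extra factor $r^{-\delta}$, for any $\delta>0$.

(ii) If $G_1\preceq\varphi_1$, $|G_2|+|\nabla_vG_2|\preceq\varphi_2$ and $\varphi_1(v')\varphi_2(u')\lesssim\varphi(v')+\varphi(u')$, then
\[
\nabla_vQ^+(G_1,G_2)\preceq I_2(\varphi).
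\]
In addition, $G\preceq\varphi$ implies $|\nu(G)|+|\nabla_v\nu(G)|\preceq I_1(\varphi)$.
\end{lemma}

\begin{proof}
The claim on $\nu$ is immediate. By symmetry we may let $G_1$ carry the variable $v'=v+a$. Since $|v|^2\le|v'|^2+|u'|^2$, the two Gaussians give $e^{-\theta'|v|^2-c|v'|^2-c|u'|^2}$ and absorb positive powers of $|a|$ and $|b|$.

(i) Integrate first over the plane $b\perp a$. Splitting at $|b|=|v|/2$ shows that, for $q=0$ or $1\le q<2$,
\[
\int_{b\perp a}|b|^{\kappa-1}|v+b|^{-q}e^{-c|v+b|^2}\dd b\lesssim1+|v|^{-q}.
\]
For $q=2$ use $\sigma^{-2}\lesssim r^{-\delta}|u'|^{2\delta-2}$.

(ii) Write $Q^+=\int G_1(v')\Pi(v,v'-v)\dd v'$, where
\[
\Pi(v,a)=|a|^{-1}\int_{b\perp a}\mathbf k(a,b)G_2(v+b)\dd b .
\]
If $O$ is a rotation and $\lambda>0$, then
\[
\Pi(v,\lambda Oa)=\lambda^\kappa|a|^{-1}\int_{b\perp a}\mathbf k(a,b)G_2(v+\lambda Ob)\dd b .
\]
For a unit vector $\zeta$, the matrix $L=|a|^{-2}\{(\zeta\cdot a)I+\zeta\otimes a-a\otimes\zeta\}$ satisfies $La=\zeta$ and $|L|\lesssim|a|^{-1}$. Taking $\lambda O=e^{\tau L}$ and differentiating at $\tau=0$ computes $\zeta\cdot\nabla_a\Pi$ without differentiating $\mathbf k$. Hence
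\begin{equation}\label{transfer}
|\nabla_vQ^+|\lesssim\iint\frac{\langle a+b\rangle|a+b|^{\kappa-1}}{|a|}\,|G_1|(v+a)\,\big(|G_2|+|\nabla_vG_2|\big)(v+b)\,\delta_0(a\cdot b)\dd a\dd b .
\end{equation}
For the term $\varphi(v')$ integrate first over $b\perp a$, which leaves the kernel $|a|^{-2}$. For the term $\varphi(u')$ integrate first over $a\perp b$, which leaves $|b|^{\kappa-2}$.
\end{proof}

\section{Conormal Estimates}

Let $Z=2r\p_r+w\p_w$. Direct computation gives
\begin{gather}
(w^2+2gr)\p_r=gZ+w\T_\perp,\qquad(w^2+2gr)\p_w=wZ-2r\T_\perp,\label{id}\\
[Z,\T]=-\T_\perp+2r(\p_rB\cdot\p_z-\p_rg\,\p_w),\qquad[\T_\perp,\T_\parallel]=w\,\p_rB\cdot\p_z+(\T_\parallel g)\p_w.\label{comm}
\end{gather}

\begin{lemma}\label{Lframe}
There are finitely many fields $W_i$ which generate $\V$ over $\Sy(1)$ and have the following properties. Off $\gamma_0$ they are smooth up to the boundary and tangent to it, and on the boundary they commute with $w\mapsto-w$. Moreover
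\[
[W_i,\T]=\sum_ja_{ij}W_j+b_i\T,\qquad a_{ij}\in\Sy(\vv),\quad b_i\in\Sy(1).
\]
\end{lemma}

\begin{proof}
In a boundary chart take the following elements of $\V$:
\[
Z,\qquad r\p_w,\qquad Y=\frac r\rho\T_\perp,\qquad V+c_Vr\p_r,
\]
where $V\in\{\p_{y_i},\sigma\p_{\eta_i}\}$ and $c_V=-gV(g)/\sigma^4$. The boundary properties are clear. The fields generate $\V$ because
\[
\rho\p_w=\frac w\rho Z-2Y+\frac r\rho\,r\p_w,\qquad2r\p_r=Z-w\p_w .
\]

We compute commutators modulo $\vv\V$, so that $\T\equiv\T_\perp$. Recall that $r\sigma^2\lesssim\rho^2$. By \eqref{comm}, $[Z,\T]\equiv-\T$ and $\frac r\rho[\T_\perp,\T_\parallel]\equiv0$. Hence $[Y,\T]\equiv-\T(r/\rho)\,\T$, and $\T(r/\rho)\in\Sy(1)$ by \eqref{slow}. Next, $[r\p_w,\T]=r\p_r-w\p_w\equiv0$. Finally $c_V\in\Sy(1)$ and $\T c_V\in\Sy(\vv)$, again by \eqref{slow}, so
\[
[V+c_Vr\p_r,\T]\equiv-V(g)\p_w-c_Vw\p_r=-c_V\T_\perp-\frac{V(g)(w^4+w^2+r^2)}{\sigma^4}\p_w\equiv-c_V\T .
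\]
The last step uses $(\rho^4+\rho^2)/\sigma^2\lesssim\vv\rho$.

In the interior take $\p_x$ and $\vv\p_v$. Multiply all these fields by a partition of unity $\zeta(x)$. This is harmless because $\T\zeta\in\Sy(\vv)$.
\end{proof}

For a word $W^A$ of length $|A|$ in these fields, define the pointwise quantity
\[
|\phi|_l=\sum_{|A|\le3,\ i+|A|\le l}|\p_t^iW^A\phi| .
\]
Any other finite generating family gives an equivalent quantity.

\begin{lemma}\label{Llin}
Let $(\p_t+\T)\phi=H$ for $t\ge t_-$, with the specular boundary condition.

(i) Suppose that $\phi$ is smooth, or that $l\le2$ and $|\phi|_3+|H|_2$ is locally bounded. Then along almost every trajectory
\[
|\phi|_l(t)\lesssim e^{C\vv(t-t_-)}|\phi|_l(t_-)+\int_{t_-}^te^{C\vv(t-s)}|H|_l(s)\dd s .
\]

(ii) Let $\phi$ be given by Duhamel's formula, and let $|H|_l\le m(t,|v|)$ with $m>0$ continuous. If $\phi(t_-)=0$ and $H=0$ near $t_-$, then
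\[
|\phi|_l\lesssim\int_{t_-}^te^{C\vv(t-s)}m(s,|v|)\dd s .
\]
For $l=1$ one may allow any such $H$ and any Lipschitz specular $\phi(t_-)$, by adding the term
\[
e^{C\vv(t-t_-)}\sup\big(|H|+\vv|\phi|+\vv|\nabla\phi|\big)(t_-),
\]
where the supremum is over points of speed $|v|$.
\end{lemma}

\begin{proof}
(i) By Lemma \ref{Lframe}, $[W^A,\T]$ is a sum of terms $aW^{A'}$ with $|A'|\le|A|$, $a\in\Sy(\vv)$, and terms $bW^{A'}\T$ with $|A'|<|A|$, $b\in\Sy(1)$. Substituting $\T\phi=H-\p_t\phi$ gives
\[
|(\p_t+\T)\p_t^iW^A\phi|\lesssim\vv|\phi|_l+|H|_l .
\]
Each $\p_t^iW^A\phi$ is specular, so it is continuous at reflections, and Gronwall's inequality applies. In the non-smooth case, the last display bounds $w\p_r$ of each word of length at most two. These words are therefore locally Lipschitz up to the boundary off $\gamma_0$, which suffices.

(ii) Cut $H$ off to $\{r\ge\delta,\ |v|\le1/\delta\}$ and mollify on a much smaller scale. The cutoffs are bounded in $\Sy(1)$, so the approximations satisfy $|H_\delta|_l\lesssim m$. By Lemma \ref{Lvel}, the solution with source $H_\delta$ and zero data vanishes near $\gamma_0$. Elsewhere its trajectories have finitely many transversal reflections, near which $H_\delta=0$. So it is smooth. Apply (i) and let $\delta\to0$.

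The free evolution of Lipschitz specular data is locally Lipschitz off $\gamma_0$, and the chain rule holds almost everywhere. At such a point, replace the data by a function in $C_c^\infty(\Omega\times\R^3)$ with the same first jet at the foot of the trajectory, and apply (i).
\end{proof}

The second generating family is adapted to $Q$. Its letters are
\[
rD_r,\quad D_y,\quad v\cdot\nabla_v\quad(\text{weight }0),\qquad\qquad\p_{\bar v},\quad\sqrt r\,\p_w\quad(\text{weight }1).
\]
In the interior they are $\p_x$, of weight $0$, and $\p_v$, of weight $1$. Let $j(A)$ be the total weight of a word $\D^A$. Since $w\p_w=v\cdot\nabla_v-\bar v\cdot\p_{\bar v}$ and
\[
\rho\p_w=\frac{\rho}{w^2+r\sigma^2}\big(w\cdot w\p_w+\sigma\sqrt r\cdot\sigma\sqrt r\,\p_w\big),
\]
in each chart we have
\begin{equation}\label{equiv}
|\phi|_l\asymp\sum_{|A|\le3,\ i+|A|\le l}\sigma^{j(A)}|\p_t^i\D^A\phi| .
\end{equation}
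The operators $Q$ and $Q^+$ are local in $x$, homogeneous in $v$, and invariant under translations and orthogonal maps of $v$. Hence every letter obeys the Leibniz rule for them, and so do $D_r$ and $\p_w$. The letter $v\cdot\nabla_v$ produces in addition $3+\kappa$ times the undifferentiated term.

\begin{proposition}\label{Pcon}
Under the hypotheses of Theorem \ref{T1}, $|F|_1\lesssim\vv e^{\varpi t\vv-\theta_1|v|^2}$. Under those of Theorem \ref{T2}, $|F|_l\preceq1$ for every $l$.
\end{proposition}

\begin{proof}
\emph{Step 1. The collision term.} Let $M=\vv e^{\varpi(t-t_-)\vv-\theta_l|v|^2}$, and suppose that $|G|_{l-1}\lesssim e^{-\theta_{l-1}|v|^2}$ with $\theta_{l-1}>\theta_l>0$. We claim that
\begin{equation}\label{tame}
|Q(G,G)|_l\le C_0\vv|G|_l+C_\varpi M\Big(1+\sup_v\frac{|G|_l}M\Big),
\end{equation}
with $C_0$ independent of $\varpi$.

Expand by the Leibniz rule and \eqref{equiv}. The local term in which all derivatives fall on the second factor of $\nu(G)G$ gives $C_0\vv|G|_l$. The other loss terms are controlled because $\sigma^{-3}$ is uniformly locally integrable in $v$.

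For a gain term of top order, use $|v'|^2+|u'|^2=|v|^2+|u|^2$ and $a=u-u'$ to get
\[
M(v')e^{-\theta_{l-1}|u'|^2}\le C_\varpi M(v)e^{-c|a|^2-c|u'|^2}.
\]
After integrating over $b\perp a$ in \eqref{carl}, it remains to prove that
\[
\int|a|^{-1}e^{-c|a|^2}\Big(\frac{\sigma(v)}{\sigma(v+a)}\Big)^j\dd a\lesssim1,\qquad j\le3 .
\]
Since $\sigma(v)\lesssim\sigma(v+a)+|a|^{1/2}+|a|$, the ratio to the power $j$ is $\lesssim1+|a|\langle a\rangle^2\sigma(v+a)^{-3}$. This gives the bound. The lower-order gain terms reduce to the same integral by
\[
\sigma(v')^{-p}\sigma(u')^{-q}\le\sigma(v')^{-p-q}+\sigma(u')^{-p-q}.
\]

\emph{Step 2. Removing the data.} For Theorem \ref{T1} let $t_-=0$ and $R=0$. For Theorem \ref{T2} let $t_-=-1$. As is usual for hyperbolic problems \cite{RM}, we extend $F$ to $t\le0$ by a Borel sum
\[
\sum_j\chi(t/\epsilon_j)\frac{t^j}{j!}F^{(j)},
\]
which vanishes for $t\le-\frac12$ and has all derivatives $\preceq1$. Then
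\[
(\p_t+\T)F=Q(F,F)+R\quad\text{on }[-1,T],
\]
where $R$ is smooth, has all derivatives $\preceq1$, and vanishes for $t\ge0$. Every $F^{(j)}$ is specular, and so is every $\T F^{(j)}$, because $Q$ commutes with reflections. Hence the extended $F$ and $R$ are specular.

\emph{Step 3. Iteration.} Fix $l$ and exponents $\theta>\theta_*>\theta_0>\dots>\theta_l>0$. Suppose the bounds of orders $1,\dots,l$, with the corresponding weights $M$, hold on $[t_-,t_0]$. Extend $F$ past $t_0$ by a finite-order reflection in $t$, and call the extension $F^0$. If $t_0=t_-$, take $F^0$ constant in time. Define $F^{n+1}$ by Duhamel's formula from $t_-$, with the data of $F$ and the source $Q(F^n,F^n)+R$. Then $F^n=F$ for $t\le t_0$.

On $[t_0,t_0+\tau]$ this iteration is a contraction in the norm $\sup e^{(\theta_*-(t-t_0))|v|^2}|\cdot|$, because
\[
\int_{t_0}^t\vv e^{-(t-s)|v|^2}\dd s\lesssim\sqrt\tau .
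\]
By \eqref{gauss}, $\tau<\theta_*-\theta_0$ can be chosen independently of $t_0$. Thus $F^n\to F$ and $|F^n|\lesssim e^{-\theta_0|v|^2}$.

We bound the derivatives of $F^n$ uniformly in $n$, by induction on the order. At order $l$ put $\|G\|=\sup e^{-\Lambda(t-t_-)}|G|_l/M$. The bound at the previous order decays at a Gaussian rate strictly larger than $\theta_l$, so \eqref{tame} applies. With Lemma \ref{Llin}(ii) it gives
\[
\|F^{n+1}\|\le C_\varpi+\Big(\frac{CC_0}{\varpi-C}+\frac{C_\varpi}\Lambda\Big)\|F^n\| .
\]
Choose $\varpi$ large and then $\Lambda$ large. The resulting bound passes to the weak limit. Finitely many steps cover $[t_-,T]$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
Let $M$ be the bound on $|F|_1$ in Proposition \ref{Pcon}. It controls $\p_tF$ and $\rho\nabla_vF$. The equation gives $|\T_\perp F|\lesssim\vv M$. Then \eqref{id} yields
\[
\rho^2|\p_rF|\lesssim(g+|w|\vv+r)M\lesssim\vv^2M .
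\]
The remaining components of $\nabla_xF$ are combinations of $\p_yF$ and $|v|\nabla_vF$. Finally, $\alpha\lesssim\rho^2$.
\end{proof}

\section{Lipschitz Estimate}

Assume from now on the hypotheses of Theorem \ref{T2}, with $F$ extended as above. Put $\nu=\nu(F)$ and $J=Q^+(F,F)+R$, so that
\[
(\p_t+\T+\nu)F=J .
\]
We use two conventions. First, every estimate is also asserted for all time derivatives of the quantity concerned. These only add terms $\p_t^j\nu\,\p_t^{i-j}F$, which are covered by induction on $i$. Second, every estimate for $J$ is also asserted for $\nu$, with the same or a simpler proof. We also note that adding $\nu$ to the operator in Lemma \ref{Llin}(i) costs only a factor $e^{C\vv}$, by induction on $l$.

Proposition \ref{Pcon} and its proof give $|F|_3+|J|_3\preceq1$. By the equation, $|\T_\perp F|_2\preceq1$. So \eqref{id} gives
\begin{equation}\label{start}
|D_rF|_2\preceq d^{-1},\qquad|\p_wF|_2\preceq\rho^{-1},\qquad|\nabla F|\preceq d^{-1}.
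\end{equation}
Lemmas \ref{Lint} and \ref{LQ}(i) now give $|\nabla J|\preceq r^{-1/2}$. Hence $J$ is continuous up to the boundary, where it is specular. Solving the equation for $\p_rF$ shows that $F$ is $C^1$ off $\gamma_0$.

For large $K$ define the gliding region
\[
\G_K=\{\rho\le\min(|v|^2,1)\,e^{-K\vv}\}.
\]
In it $\sigma\asymp|v|\asymp|\eta|$, $d\asymp\rho^2/|v|^2$ and $w^2+2gr\asymp\rho^2$. ``On $\G$'' means on $\G_K$ for some $K$. By Lemma \ref{Lvel}, trajectories through $\G_{K'}$ stay in $\G_K$ when $K'-K$ is large. Off $\G_K$, either $|v|\le1$ and $d\asymp\rho\asymp\sigma^2$, or $|v|\ge1$ and $d^{-1}\lesssim e^{C\vv}$.

\begin{lemma}\label{Loff}
Let $0\le\delta<1$. If $|\nabla J|\preceq r^{-\delta}$, then $|\nabla F|\preceq d^{-\delta}$ off $\G_K$, for every $K$.
\end{lemma}

\begin{proof}
For $|v|\ge1$ use \eqref{start}. For $|v|\le1$, every reflection of the trajectory has $|w|=\rho\gtrsim|v|^2\gtrsim g$. Since $\dot w=-g$, the number of reflections is bounded.

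On the boundary, $\p_zF$ and $\T_\perp F$ are even in $w$ and $\p_wF$ is odd. Therefore
\[
|\p_rF(w)+\p_rF(-w)|=2g|\p_wF|/|w| ,
\]
and a reflection multiplies $|\nabla F|$ by at most a constant. Between reflections,
\[
|(\p_t+\T)\nabla F|\lesssim|\nabla F|+r^{-\delta}.
\]
Conclude by Gronwall's inequality and Lemma \ref{Lvel}.
\end{proof}

Let $J^\flat,\nu^\flat,B^\flat$ be the values at $r=w=0$, viewed as functions of $(t,z)$. Let $F^\flat$ solve
\[
(\p_t+B^\flat\cdot\p_z+\nu^\flat)F^\flat=J^\flat,\qquad F^\flat|_{t=-1}=0 .
\]
The field $B^\flat$ generates the geodesic flow of $\p\Omega$. Its commutators with $\p_y$ and $|\eta|\p_\eta$ are combinations of these fields with coefficients $O(|\eta|)$. The functions $J^\flat,\nu^\flat$ inherit the bounds of $J,\nu$ on three tangential derivatives. Hence $|F^\flat|_3\preceq1$ on $\G$. The difference $f=F-F^\flat$ is specular and satisfies
\begin{equation}\label{feq}
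(\p_t+\T+\nu)f=H:=(J-J^\flat)-(\nu-\nu^\flat)F^\flat-(B-B^\flat)\cdot\p_zF^\flat .
\end{equation}

\begin{lemma}\label{Lsub}
Let $0\le\delta<\frac14$, and suppose that on $\G$
\begin{equation}\label{Jb}
|\p_rJ|_2\preceq r^{-1/2-\delta},\qquad|\p_wJ|_2\preceq|v|^{-1}r^{-\delta}.
\end{equation}
Then on $\G$
\[
|H|_2\preceq d^{1/2}r^{-\delta},\qquad|f|_2\preceq d^{1/2-\delta},\qquad|\p_rF|_1\preceq d^{-1/2}r^{-\delta},\qquad|\p_wF|_1\preceq\sigma^{-1}d^{-\delta}.
\]
\end{lemma}

\begin{proof}
A word containing $r\p_r$ or $\rho\p_w$ annihilates $J^\flat$. Applied to $J$, it is bounded by
\[
r|\p_rJ|_1+\rho|\p_wJ|_1\preceq d^{1/2}r^{-\delta}.
\]
For a word in $\p_z$, integrate \eqref{Jb} along the path $(r,w)\to(d,w)\to(d,0)\to(0,0)$, which gives $d^{1/2-\delta}$. The last term of $H$ is $\preceq r$, together with its words of length two. This bounds $|H|_2$.

Lemmas \ref{Llin}(i) and \ref{Lvel} then bound $|f|_2$, and hence $|\p_wF|_1$. By \eqref{feq}, $|\T_\perp f|_1\preceq d^{1/2}r^{-\delta}$. The bound on $\p_rF=\p_rf$ follows from \eqref{id}.
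\end{proof}

\begin{proposition}\label{Phalf}
The estimates \eqref{Jb} hold with $\delta=0$. Consequently $|\nabla F|\preceq d^{-1/2}$ and $|\nabla_vF|\preceq\sigma^{-1}$ everywhere.
\end{proposition}

\begin{proof}
We may replace $\p_r$ by $D_r$, since their difference lies in $\V$. By \eqref{equiv} we must estimate $\D^AD_rJ$ and $\D^A\p_wJ$ for $|A|\le2$, and we are allowed a factor $|v|^{-j(A)}$. In a Leibniz expansion, let $p$ and $q$ be the weights of the words $A_1$ and $A_2$ falling on the two factors, so that $p+q=j(A)$. Below, $\delta>0$ is small.

\emph{Step 1. The estimate with a small loss.} By \eqref{start} and Lemmas \ref{Lint} and \ref{LQ}(i),
\begin{equation}\label{Dr}
Q^+(\D^{A_1}D_rF,\D^{A_2}F)\preceq|v|^{-p-q}r^{-1/2},
\end{equation}
with an extra factor $r^{-\delta}$ only when $q=2$. Next,
\[
\D^{A_1}\p_wF\preceq\sigma^{-p-1}d^{-1/2}\lesssim r^{-\delta}\sigma^{-p-1}d^{\delta-1/2}.
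\]
The same lemmas give $Q^+(\D^{A_1}\p_wF,\D^{A_2}F)\preceq|v|^{-q-1}r^{-2\delta}$. Thus \eqref{Jb} holds for every positive $\delta$.

Apply Lemma \ref{Lsub} on $\G$. Off $\G$ use \eqref{start}, and Lemma \ref{Loff} with exponent $\frac12$. We obtain, everywhere,
\begin{equation}\label{mid}
D_rF\preceq d^{-1/2}r^{-\delta},\qquad\nabla_vF\preceq\sigma^{-1}d^{-\delta},\qquad|\p_wF|_1\preceq\sigma^{-2}d^{-\delta}.
\end{equation}

\emph{Step 2. Removing the loss.} If $q=2$ in \eqref{Dr}, then $A_1$ is empty. By \eqref{mid}, $D_rF\preceq r^{-2\delta}d^{\delta-1/2}$, so that term is $\preceq|v|^{-2}r^{-3\delta}$. This proves the first bound in \eqref{Jb} with $\delta=0$.

For the second, commute $\p_w$ to the left. The only nonzero commutator is $[\p_w,v\cdot\nabla_v]=\p_w$. So we must estimate $\p_wQ^+(\D^{A_1}F,\D^{A_2}F)$.

Suppose one word is empty, say $A_2$. Apply Lemma \ref{LQ}(ii) with $\varphi_1=\sigma^{-p}$ and $\varphi_2=\sigma^{-1}d^{-\delta}$. By Young's inequality we may take $\varphi=\sigma^{-p-1}d^{-3\delta}$. Lemma \ref{Lint} shows that $I_2(\varphi)$ is bounded if $p=0$, and is $\lesssim1+|v|^{-2}$ if $p=1,2$.

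Otherwise both words have length one. Distribute $\p_w$. By \eqref{mid} the factor receiving it is $\preceq\sigma^{-3}d^{-\delta}$, so Lemma \ref{LQ}(i) gives $|v|^{-q-1}$ or $|v|^{-p-1}$. In all cases the term is $\preceq|v|^{-p-q-1}$, as required.

The last assertions follow from Lemma \ref{Lsub} with $\delta=0$ and from Lemma \ref{Loff}.
\end{proof}

The remaining half power of $d$ comes from a cancellation. The \emph{loop} $\ell$ of a point of $\G$ is the orbit of $\T_\perp$ through it, from $r=0$ back to $r=0$. On $\ell$ the quantities $t,z,|v|$ are constant and $\rho$ varies by a bounded factor. The duration of $\ell$ is $\asymp\rho/|v|^2$. Write $\|\cdot\|_\ell$ for the supremum on $\ell$.

\begin{lemma}\label{Lloop}
Let $\phi$ be specular on $\G$, with $(\p_t+\T+\nu)\phi=H_\phi$ and $|\phi|_3+|H_\phi|_2$ locally bounded. Put
\[
\mathcal E=|H_\phi|+|ZH_\phi|+|\phi|+|\p_t\phi|+\sqrt d\,\big(|\phi|_2+|H_\phi|_1\big).
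\]
Then on $\G$
\[
|\T_\perp\phi|+|(\p_t+\T)Z\phi|\lesssim\vv\|Z\phi\|_\ell+\vv^C\|\mathcal E\|_\ell .
\]
\end{lemma}

\begin{proof}
Since $\phi$ is specular, it has the same value at the two ends of $\ell$. Hence $\T_\perp\phi$ vanishes somewhere on $\ell$. From $\T_\perp\phi=H_\phi-\nu\phi-\p_t\phi-\T_\parallel\phi$ we get
\[
\|\T_\perp\phi\|_\ell\lesssim\vv\|\mathcal E\|_\ell+\frac\rho{|v|^2}\|\T_\perp\T_\parallel\phi\|_\ell .
\]
By \eqref{comm},
\[
\frac\rho{|v|^2}|\T_\perp\T_\parallel\phi|\lesssim\sqrt d\,\big(|\T_\perp\phi|_1+|\phi|_1\big)+|v|\rho|\p_w\phi| .
\]
The equation bounds the first term on the right by $\vv^C\mathcal E$. By \eqref{id}, the second is $\lesssim|v||Z\phi|+\sqrt d\,|\T_\perp\phi|$. As $d$ is small on $\G$, the last term can be absorbed. This bounds $\T_\perp\phi$. Finally, \eqref{comm} gives
\[
(\p_t+\T+\nu)Z\phi=ZH_\phi-(Z\nu)\phi+\T_\perp\phi+2r(\p_rg\,\p_w-\p_rB\cdot\p_z)\phi ,
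\]
and the last term is $\lesssim\vv\sqrt d\,|\phi|_1$.
\end{proof}

\begin{proof}[\textbf{Proof of the estimate in Theorem \ref{T2}}]
We show that, for $\beta=\frac34$ and $\beta=1$,
\begin{equation}\label{boot}
|\nabla J|\preceq r^{\beta-1}\quad\Longrightarrow\quad|\nabla_xF|\preceq d^{\beta-1}.
\end{equation}

\emph{Step 1. The source.} Lemma \ref{LQ}(ii), with $G_1=\p_wF$, $G_2=F$ and $\varphi=\sigma^{-2}$, gives $\p_w^2J\preceq|v|^{-2}$ on $\G$. Fix a point $(r,w,z)$ and its value of $\rho$, and suppress $(t,z)$. Since $J$ is even at $r=0$, we have $J(r,\rho)-J(r,-\rho)\preceq r^\beta$. Taylor's formula in $w$ now gives
\[
\rho\,\p_wJ(r,0)\preceq r^\beta+\rho^2/|v|^2\lesssim d^\beta .
\]
Hence $\rho\,\p_wJ(r,w)\preceq d^\beta$, and therefore $|H|+|ZH|\preceq d^\beta$. Integrating \eqref{feq} along trajectories gives $f\preceq d^\beta$, and likewise for $\p_tf$. With Proposition \ref{Phalf} and Lemma \ref{Lsub}, we conclude that $\mathcal E\preceq d^\beta$ for $\phi=f$.

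\emph{Step 2. The estimate of $Zf$.} Choose $K$ so that the preceding estimates hold on $\G_K$. Choose $K'$ so that trajectories through $\G_{K'}$, and the loops of their points, stay in $\G_K$. For a fixed speed $|v|$ and $\epsilon>0$, let
\[
N(t)=\sup_{\G_K}\frac{|Zf(t)|}{d^\beta+\epsilon}<\infty .
\]
On $\G_K\setminus\G_{K'}$, Lemma \ref{Loff} gives $Zf=ZF\preceq d^\beta$. On $\G_{K'}$, integrate Lemma \ref{Lloop} along the trajectory; note that $Zf$ is continuous at reflections. By Lemma \ref{Lvel},
\[
N(t)\le N_0+C\vv\int_{-1}^te^{C\vv(t-s)}N(s)\dd s,\qquad N_0\preceq1 .
\]
Hence $N\preceq1$, uniformly in $\epsilon$. Using Lemma \ref{Lloop} once more,
\begin{equation}\label{fast}
|ZF|+|\T_\perp F|\preceq d^\beta\quad\text{on }\G .
\end{equation}
By \eqref{id}, $\p_rF\preceq d^{\beta-1}$ on $\G$. Also $|\p_yF|+|v||\nabla_vF|\preceq1$ by Proposition \ref{Phalf}. Together with Lemma \ref{Loff}, this proves \eqref{boot}.

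\emph{Step 3. Conclusion.} Proposition \ref{Phalf} gives $|\nabla F|\preceq r^{-1/4}d^{-1/4}$. So the hypothesis of \eqref{boot} holds for $\beta=\frac34$, by Lemmas \ref{Lint} and \ref{LQ}(i). Then $|\nabla F|\preceq d^{-1/4}+\sigma^{-1}$, and the same lemmas give $|\nabla J|\preceq1$. Now \eqref{boot} with $\beta=1$ gives $|\nabla_xF|\preceq1$. Finally,
\[
(\p_t+\T+\nu)\nabla_vF=\nabla_vJ-F\nabla_v\nu-\nabla_xF\preceq1,
\]
and $|\nabla_vF|$ is continuous at reflections. Hence $|\nabla_vF|\preceq1$.
\end{proof}

\section{$C^1$ Regularity across the Grazing Set}

\begin{proof}[\textbf{End of the proof of Theorem \ref{T2}}]
Fix a compact interval of positive speeds. Constants may now depend on it, and $o(\cdot)$ refers to $d\to0$, uniformly in $(t,z)$. Lemma \ref{Lsub} with $\delta=0$ gives $\p_tf,\p_zf=O(\sqrt d)$. By \eqref{id} and \eqref{fast}, $\p_wF=O(\sqrt d)$. So it remains only to extend $\p_rF$ continuously to $\gamma_0\setminus\gamma_*$.

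\emph{Step 1. The functions $\p_rJ$, $\p_w^2J$ and $\p_w\p_z^\mu J$ with $|\mu|\le2$ extend continuously to $\gamma_0\setminus\gamma_*$.}
We estimated them by the integrals \eqref{carl} and \eqref{transfer}. Those integrals involve only $\nabla F$, the words $\D^AF$ with $|A|\le2$, and the words $\p_w\D^AF$ with $|A|\le1$. All of these are continuous off $\gamma_0$.

Take a sequence of points converging to a point of $\gamma_0\setminus\gamma_*$. The translated functions of $a$ and of $b$ converge almost everywhere for the measure $\delta_0(a\cdot b)\dd a\dd b$. Apart from Gaussians, their products are bounded by $\sigma(v')^{-2}$ in \eqref{transfer} and by $\sigma(v')^{-3}\sigma(u')^{-1}$ in \eqref{carl}, up to exchanging $v'$ and $u'$. By Lemmas \ref{Lint} and \ref{LQ}, the integrals stay bounded when these majorants are raised to a power slightly above one. So the integrands are uniformly integrable. Applying \eqref{carl} and \eqref{transfer} to differences, with Vitali's theorem, proves the claim.

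Since $J$ is even at $r=0$, it follows that $\p_w\p_z^\mu J=o(1)$.

\emph{Step 2. We have $|H|_2=o(\sqrt d)$.}
Lemma \ref{Lsub} with $\delta=0$ and \eqref{start} give $|D_rF|_1\preceq\sigma^{-1}d^{-1/2}$ at all velocities. By Lemmas \ref{Lint} and \ref{LQ}(i), $|\p_rJ|_1\lesssim r^{-\delta}$ for any $\delta>0$. Together with Step 1, this treats the words containing $r\p_r$ or $\rho\p_w$. It also treats the variation in $w$ of $\p_z^\mu J$, and its variation in $r$ when $|\mu|\le1$.

It remains to show that $\D^AJ(r)-\D^AJ(0)=o(\sqrt r)$, at fixed $(y,v)$, for words of length two in $D_y$ and $\p_{\bar v}$. As above, each term of $D_r\D^AJ$ is $O(r^{-2\delta})$, unless all three derivatives fall on one factor. Since $F(r)-F(0)\preceq r$, the integral over $[0,r]$ of such a term is $\lesssim I_1(\varphi)+r^{3/2}$, where
\[
\varphi=e^{\theta'|v'|^2}\big|\D^AF(r)-\D^AF(0)\big|\lesssim\int_0^r\sigma^{-2}d^{-1}\dd r' .
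\]
Split the $v'$ integral into three parts.
\begin{itemize}
\item The speeds outside $[1/L,L]$ contribute $o_{L\to\infty}(1)\sqrt r$. This is a tail of the convergent sum in Lemma \ref{Lint}.
\item Among the other velocities, those with $|w'|\ge L'\sqrt r$ contribute at most $C_L\sqrt r/L'$.
\item On the rest, $\varphi\le C_{L,L'}\sqrt r$, because $|f|_2\lesssim\sqrt d$ and $|F^\flat|_3\lesssim1$. This part contributes $O(r)$.
\end{itemize}
Let $r\to0$, then $L'\to\infty$, then $L\to\infty$.

\emph{Step 3. Expansion of the source.}
Let $H_1$ and $2H_2$ be the values of $\p_rH$ and $\p_w^2H$ on $\gamma_0$. By Step 1 they are continuous, together with their time derivatives. Evenness at $r=0$ gives $H(r,\rho)-H(r,-\rho)=o(r)$. So $\rho\,\p_wH(r,0)=o(d)$ by Taylor's formula, and therefore
\[
H=rH_1+w^2H_2+o(d),\qquad ZH=2(rH_1+w^2H_2)+o(d).
\]

\emph{Step 4. A corrector.}
Fix $\epsilon>0$. Choose smooth $\tilde H_i(t,z)$, vanishing near $t=-1$, such that $\tilde H_i$ and $\p_t\tilde H_i$ are within $\epsilon$ of $H_i$ and $\p_tH_i$. Write $P'=(\p_t+B^\flat\cdot\p_z+\nu^\flat)P$, and solve on $\gamma_0\setminus\gamma_*$
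\[
\tfrac32gP'+(\T_\parallel g)P=\tilde H_1+g\tilde H_2,\qquad P|_{t=-1}=0,\qquad P_1=\tilde H_2-\tfrac12P'.
\]
The functions $P$ and $P_1$ have three bounded derivatives in $z$.

Let $E=\frac12w^2+\int_0^rg\dd r'$. Then
\[
\T E=r\T_\parallel g+O(r^2),\qquad\T(rw)=w^2-gr .
\]
Hence the specular function $\phi=f-PE-P_1rw$ has the source
\[
H_\phi=H-r\tilde H_1-w^2\tilde H_2+H_*,\qquad|H_*|_2=O(d^{3/2}).
\]
By Steps 2 and 3,
\[
|H_\phi|_2=o(\sqrt d),\qquad|H_\phi|+|\p_tH_\phi|+|ZH_\phi|\le C\epsilon d+o(d),
\]
with $C$ independent of $\epsilon$. Integration along trajectories and Lemma \ref{Llin}(i) give $\mathcal E\le C\epsilon d+o(d)$.

Let
\[
N(t)=\limsup_{d\to0}\ \sup_{s\le t}\frac{|Z\phi(s)|}d ,
\]
which is finite by \eqref{fast}. Lemma \ref{Lloop} gives $N(t)\lesssim\epsilon+\int_{-1}^tN(s)\dd s$, so $N\lesssim\epsilon$. It also gives $\T_\perp\phi=O(d)$. By \eqref{id}, $\limsup_{d\to0}|\p_r\phi|\lesssim\epsilon$, that is,
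\[
\limsup_{d\to0}|\p_rF-gP|\lesssim\epsilon .
\]
The function $gP$ is continuous and $\epsilon$ is arbitrary. So $\p_rF$ has a continuous extension.
\end{proof}

\section*{Appendix. Non-Existence of Better Bounds}

Take data $\delta G_0$ with $|G_0|\lesssim e^{-\theta|v|^2}$. For small $\delta$, contraction in the norm $\sup e^{\theta(1-t/2)|v|^2}|\cdot|$ gives a solution $F=\delta G^\delta$ on $[0,1]$. The function $G^\delta$ solves \eqref{BE} with the kernel $\delta q_0$, so the estimates above hold for it uniformly in $\delta$. It converges uniformly to the free specular evolution $G^0$ of $G_0$.

\begin{proof}[\textbf{Proof of Theorem \ref{T3}(i)}]
Put $s=x\cdot v/|v|$ and $\lambda^2=1-|x|^2+s^2$. Then $\alpha=4|v|^2\lambda^2$, and $2\lambda$ is the length of each chord of the trajectory. Thus
\[
G^0(t,x,v)=|v|e^{-|v|^2}\operatorname{dist}\big(s-|v|t,\,2\lambda\mathbb Z\big).
\]
Take $t=1$, $|v|\asymp1$, $s\asymp\lambda$ and $\lambda\to0$. The distance equals $|s-|v|-2k\lambda|$ with $|k|\asymp\lambda^{-1}$. Moreover $|\nabla_x\lambda|\asymp\lambda^{-1}$ and $|\nabla_v\lambda|\asymp1$. Hence $\alpha|\nabla_xG^0|$ and $\sqrt\alpha|\nabla_vG^0|$ are bounded below, almost everywhere in this region.

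By \eqref{tame} and Lemma \ref{Llin}(ii), $G^\delta-G^0$ satisfies the estimate of Theorem \ref{T1} with a constant $O(\delta)$. So the lower bounds persist for small $\delta$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}(ii)}]
\emph{Step 1. Reduction.} For $v=\pm sn(x_0)$, the evenness of $\T F$ gives
\[
D_rF(t,x_0,sn)+D_rF(t,x_0,-sn)=0 .
\]
So if $\nabla_xF(t)$ has a limit at $(x_0,0)$, its normal component is zero.

Let $0\le G_0\in C_c^\infty(\Omega\times\R^3)$. For $x$ near $x_0$,
\[
F(t,x,0)=\delta^2\int_0^te^{-\delta\int_s^t\nu(G^\delta)(\tau,x,0)\dd\tau}\,Q^+(G^\delta,G^\delta)(s,x,0)\dd s .
\]
The tangential first derivatives of $G^\delta$ converge to those of $G^0$ off $\gamma_0$, by interpolation with the uniform bound on $|G^\delta|_2$. The equation then gives the convergence of $D_rG^\delta$ for $w\ne0$. By Theorem \ref{T2} and dominated convergence,
\[
\lim_{x\to x_0}D_rF(t,x,0)=\delta^2\Big\{\int_0^tD_rQ^+(G^0,G^0)(s,x_0,0)\dd s+o(1)\Big\}\qquad(\delta\to0).
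\]
It suffices to choose $G_0$ so that the integrand is nonzero at some time $s_0\in(0,1)$.

\emph{Step 2. Choice of $G_0$.} Call $\psi(v)$ admissible if it is nonnegative, even in $w$, and belongs to $C_c^\infty(\{w\neq0\})$. Every admissible $\psi$ equals $G^0(s_0,x_0,\cdot)$ for some $G_0$ and some small $s_0$. To see this, prescribe $\psi$ times cutoffs in $(t,x)$ on the particles arriving at the wall, and flow back to time zero.

Let $\mathsf S>0$ be the shape operator at $x_0$, and let $v_\tau$ be the tangential part of $v$. At $x_0$,
\[
g=\mathsf Sv_\tau\cdot v_\tau,\qquad D_r=\p_r-\mathsf Sv_\tau\cdot\nabla_v .
\]
Since $\T G^0$ is even, the even part of $D_rG^0(s_0,x_0,\cdot)$ is $\mathcal L\psi$, where
\[
\mathcal L=\frac gw\,\p_w-\mathsf Sv_\tau\cdot\nabla_v .
\]
The odd part does not contribute at $v=0$. So the integrand at time $s_0$ equals $\mathcal B(\mathcal L\psi,\psi)$, where
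\[
\mathcal B(\psi_1,\psi_2)=Q^+(\psi_1,\psi_2)(0)+Q^+(\psi_2,\psi_1)(0).
\]

Suppose that $\mathcal B(\mathcal L\psi,\psi)=0$ for all admissible $\psi$. By polarization, $\mathcal B(\psi_1,\psi_2)$ is unchanged when both arguments are transported by the local flow of $\mathcal L$. By \eqref{carl}, $\mathcal B$ is given by a nonzero, rotation invariant, nonnegative measure on $\{a\cdot b=0\}$. Choose $(a,b)$ in its support with nonzero $w$-components $a_w,b_w$. Along the flow,
\[
\frac{\mathrm d}{\mathrm d\tau}(a\cdot b)=a_wb_w\,\mathsf S\zeta\cdot\zeta\ne0,\qquad\zeta=\frac{a_\tau}{a_w}-\frac{b_\tau}{b_w}\neq0 .
\]
Also, $a$ is not orthogonal to the reflection of $b$. So after a short time, neither the image of $b$ nor its reflection is orthogonal to the image of $a$.

Now let $\psi_1$ and $\psi_2$ be sufficiently narrow even bumps at $a$ and $b$. Then $\mathcal B(\psi_1,\psi_2)$ is positive before the transport and zero after it. This contradiction completes the proof.
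\end{proof}

\end{document}
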